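\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{defi}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\ep}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cqfd}{\hfill$\Box$\par\medskip}
\newcommand{\step}[1]{\medskip\noindent{\em #1}\par\noindent}
\begin{document}
\title{Differential equations with typical singular fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.} In the worst case, a divergence free field needs a
full derivative to generate a unique flow. We show that for a typical field
the threshold is half a derivative. For every divergence free
$b\in L^2_tH^s_x$ with $s>1/2$, the field $b+c$ has a unique flow for almost
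every constant vector $c$. Conversely, there is an explicit random field,
H\"older continuous of any prescribed order below $1/2$, whose addition to any
bounded divergence free field almost surely destroys uniqueness and produces
anomalous dissipation. Hence, in the sense of prevalence, almost every
divergence free field of class $C^\alpha_{t,x}$ is well posed if $\alpha>1/2$,
and almost every one is ill posed if $\alpha<1/2$.

\section{Introduction}
We consider the equation
\begin{equation}
\partial_tX(t,x)=b(t,X(t,x)),\qquad X(0,x)=x,\label{ode}
\end{equation}
for $t\in[0,1]$ on the torus $\T^d=(\R/2\pi\Z)^d$, $d\ge2$, with a field $b$
which is divergence free but far from Lipschitz. To construct a flow, one takes
smooth fields $b_n\to b$ in $L^1$ whose flows are nearly incompressible,
\begin{equation}
C^{-1}\le \det d_xX_n\le C,\label{incomp}
\end{equation}
and asks whether $X_n$ converges strongly. The answer is governed by the case
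$\kappa=0$ of
\begin{equation}
\partial_tu+\dv(b\,u)=\kappa\,\Delta u.\label{pde}
\end{equation}
We call $b$ {\em well posed} if bounded solutions to \eqref{pde} with
$\kappa=0$ are determined by $u(0)$, and also by $u(1)$. In that case
\eqref{ode} has a unique measure preserving flow, and every sequence $X_n$ as
above converges to it. There is then also no {\em anomalous dissipation}, that
is no bounded datum for which the solutions $u_\kappa$ satisfy
$\liminf_{\kappa\to0}\|u_\kappa(1)\|_{L^2}<\|u(0)\|_{L^2}$.

Fields with one derivative, in the Sobolev or $BV$ sense, are well posed
\cite{DL,Am}. No H\"older condition of order $\alpha<1$ suffices \cite{ABC}.
The counterexamples are finely tuned however, which leaves the following
question (see \cite{CHR}).

\medskip
\noindent{\bf Question.} {\em Below one derivative, is ill posedness the
exception or the rule?}
\medskip

We use the standard translation invariant substitute for Lebesgue measure in a
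Banach space $V$ \cite{HSY}. A Borel set $S\subset V$ is {\em prevalent} if
there is a compactly supported probability measure $m$ such that, for
{\em every} $b\in V$, one has $b+w\in S$ for $m$-a.e.\ $w$. A property holds
for {\em almost every} element of $V$ if it holds on a prevalent set. Prevalent
sets are dense and stable under countable intersections. Let $V^\alpha$ be the
space of divergence free fields in $C^\alpha([0,1]\times\T^d)$.

\begin{theorem}\label{main}
Let $d\ge2$.

(i) If $1/2<\alpha<1$, almost every $b\in V^\alpha$ is well posed.

(ii) If $0<\alpha<1/2$, then for almost every $b\in V^\alpha$, bounded
solutions to \eqref{pde} with $\kappa=0$ are not determined by $u(0)$, there is
anomalous dissipation, and \eqref{ode} has several solutions for a.e.\ $x$.
\end{theorem}

Each half comes from a stronger statement. Above $1/2$ it is enough to perturb
the field by a constant, and no continuity is needed.

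\begin{theorem}\label{above}
Let $s>1/2$ and let $b\in L^2([0,1],H^s(\T^d))$ be divergence free. Then $b+c$
is well posed for a.e.\ $c\in\R^d$. Moreover, for all $R,\eta>0$, the flows
$X_c$ of $b+c$ satisfy
\[
\sup_t|X_c(t,x)-X_{c'}(t,x')|\le L\,(|x-x'|+|c-c'|)
\]
for $(c,x),(c',x')\in B_R\times\T^d$ outside a set of measure at most $\eta$.
The constant $L$ depends only on $d,s,R,\eta$ and $\|b\|_{L^2H^s}$.
\end{theorem}

Below $1/2$ we perturb by shear flows with diffusing phases. Fix
$0<\beta<1/2$ and an amplitude $\delta>0$. Put $\lambda_m=4^m$, $x_{d+1}=x_1$
and
\begin{equation}
w(t,x)=\delta\sum_{m\ge0}\sum_{j=1}^d\lambda_m^{-\beta}
\cos\big(3\lambda_mx_{j+1}+\phi_{m,j}(t)\big)\,e_j.\label{defw}
\end{equation}
The $\phi_{m,j}$ are independent Brownian motions on $\T$, with generator
$\lambda_m\partial_\phi^2$ and uniform initial law. The field $w$ is divergence
free, and almost surely it lies in $V^\alpha$ for all $\alpha<\beta$.

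\begin{theorem}\label{below}
Let $b\in L^\infty(\R_+\times\T^d)$ be any deterministic divergence free field.
Consider \eqref{ode} and \eqref{pde} for the field $b+w$.

(a) There is $C=C(d,\beta,\delta,\|b\|_\infty)$ such that for all $\kappa>0$,
$t\ge0$ and all deterministic data with zero mean
\[
\E\|u_\kappa(t)\|_{L^2}^2\le C\,e^{-t/C}\,\|u(0)\|_{L^2}^2.
\]

(b) Almost surely, on every interval $[0,T]$, there is anomalous dissipation
for some smooth datum, and \eqref{pde} with $\kappa=0$ has a nonzero bounded
solution with $u(0)=0$.

(c) If $b$ is continuous, then almost surely \eqref{ode} has several solutions
on every $[0,T]$ for a.e.\ $x$.
\end{theorem}

Section \ref{elementary} fixes the notations, explains the exponent and deduces
Theorem \ref{main} from the other two. Section \ref{prelim} contains two
lemmas. Theorem \ref{above} is proved in section \ref{secabove} and Theorem
\ref{below} in section \ref{secbelow}. The latter also shows that $1/2$ is sharp
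in Theorem \ref{above} for autonomous fields when $d\ge3$. The last section
says what is left open.

\bigskip

The theory with one derivative is due to DiPerna and Lions \cite{DL} and
Ambrosio \cite{Am}. Bianchini and Bonicatto \cite{BB} extended it to nearly
incompressible fields, which proved Bressan's compactness conjecture. Crippa
and De Lellis \cite{CD} and Jabin \cite{Ja} estimate directly the distance
between two trajectories outside a small set of initial data, assuming a bound
on the compression instead of the divergence. We follow this point of view, and
our starting point is the question of optimal conditions raised in \cite{Ja}.
For counterexamples below one derivative, see \cite{Ai,De,ABC,CK}.

The closest earlier work is by Colombo, Hess-Childs and Rowan \cite{CHR}, who
found the threshold $1/2$ for a class of random fields. Their autonomous fields
are sums of independent scales, each with a finite range of dependence. For
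$\alpha>1/2$ they obtain almost surely a unique Lipschitz flow away from the
zeros of the field. For $\alpha<1/2$ and $d\ge4$ they construct an ill posed
example in their class, with one scale active at a time. They also treat fields
that decorrelate in time. Their positive result covers all trajectories that
avoid the zeros, and in that respect it is stronger than ours. On the other
hand Theorem \ref{above} assumes nothing on the structure of $b$ or on its
zeros, and Theorem \ref{below} holds on top of an arbitrary field. This is what
allows a statement about the whole space $V^\alpha$. Uniqueness is also known
to be generic in the sense of Baire for the $L^p$ topologies, in which smooth
fields are dense \cite{Li}.

The idea of integrating the oscillations of a field along trajectories, on
average over a velocity variable, is that of Champagnat and Jabin \cite{CJ}.
They treat Newton's equations with a force in $H^{3/4}$. For straight lines, the
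gain of half a derivative is the averaging lemma of \cite{GLPS}. Young
integration of a field averaged along a curve comes from \cite{CG} and is also
used in \cite{CHR}. Regularization by a prevalent {\em rough} additive path is
proved in \cite{GG}. The new point in section \ref{secabove} is that almost the
full half derivative is gained along the trajectories of the rough field
itself.

Anomalous dissipation is known for specially designed fields
\cite{DEIJ,CCS,AV} and for Kraichnan's model, which is white in time
\cite{LR,Ro}. Shears with random phases go back to \cite{Pi}, and fields whose
correlation time depends on the scale are discussed in \cite{CGHKV}. As in
\cite{Ro}, we study the law of two particles by an argument of Nash's type
\cite{Na}. Here that law solves no closed equation. We therefore keep the phases
as variables and use a cross term of the kind familiar in hypocoercivity
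\cite{DMS}.

\section{Elementary considerations}\label{elementary}
\subsection{Classical facts and notations}
Solutions to \eqref{pde} are taken weakly continuous in time. We use two
results of Ambrosio, see \cite{Am,AC}.

\smallskip
\noindent{\em Superposition principle.} Let $u\ge0$ have finite mass and solve
$\partial_tu+\dv(Bu)=0$, with $\iint|B|\,u<\infty$. Then there is a measure on
the integral curves of $B$ whose marginal at each time $t$ has density $u(t)$.

\smallskip
\noindent{\em Existence of the flow.} Let $b\in L^1$ be divergence free, and
assume that bounded solutions with $\kappa=0$ are determined by $u(0)$. Then
\eqref{ode} has a measure preserving flow $X$, unique up to null sets, and
$u(t)$ is the image of $u(0)$ by $X(t,\cdot)$.

\smallskip
The other properties of a well posed field follow. Under \eqref{incomp}, the
images of a bounded density by $X_n(t,\cdot)$ are bounded and converge weakly to
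the unique solution. Thus $\psi(X_n)\rightharpoonup\psi(X)$ for each $t$ and
each continuous $\psi$. Using this for $\psi$ and $\psi^2$ gives strong
convergence. Next, a solution $u$ is the weak limit of the viscous solutions
issued from $u(0)$, and also of the backward ones issued from $u(1)$. Hence
$\|u(0)\|_{L^2}\le\|u(1)\|_{L^2}\le\liminf\|u_\kappa(1)\|_{L^2}$.

In sections \ref{prelim} and \ref{secabove}, frequencies $\mu,\nu$ belong to
$\{1,2,4,\dots\}$ and lengths $\sigma,\tau$ to $\{1,\frac12,\frac14,\dots\}$.
The letters $I,J$ denote dyadic subintervals of $[0,1]$, and $\|g\|_I$ is the
norm in $L^2(I\times\T^d)$. A function $g\in L^2$ has {\em frequency} $\nu$ if
its Fourier coefficients in $x$ are supported in $\nu/2<|\xi|\le\nu$, or in
$|\xi|\le1$ when $\nu=1$. For points of the torus, $|x-x'|$ is their distance.

\subsection{Where the exponent comes from}
The following two computations are only a guide. If $g$ has frequency $\nu$,
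Plancherel's identity in $x$, and then in $t$, gives
\begin{equation}
\int_{B_R}\int_{\T^d}\Big|\int_0^1g(t,x+ct)\,dt\Big|^2dx\,dc
\le\frac{C_R}{\nu}\,\|g\|_{[0,1]}^2.\label{free}
\end{equation}
Take for $g$ the part of $d_xb$ of frequency $\nu$. Its integral along a typical
line is of order $\nu^{1/2-s}$, which is summable if $s>1/2$. The difficulty is
that trajectories are very far from being lines at the scale $1/\nu$.

In the other direction, level $m$ of $w$ moves a particle by
$\lambda_m^{-1-\beta}$ during its correlation time $\lambda_m^{-1}$. A random
walk with such steps covers one wavelength in a time $\lambda_m^{2\beta-1}$.
These times are summable if $\beta<1/2$.

\subsection{Comments on prevalence}
We first check measurability. For a test function $\psi$, consider the fields
$b\in V^\alpha$ for which \eqref{pde} with $\kappa=0$ has a solution such that
\begin{equation}
|u|\le1,\qquad u(0)=0,\qquad \iint u\,\psi\ge1.\label{nontrivial}
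\end{equation}
They form a closed set, by weak compactness. Let $\psi$ run through a countable
dense family, and do the same with $u(1)=0$. It follows that forward uniqueness
and well posedness both define $G_\delta$ sets. For fixed $\kappa>0$ and a fixed
datum, $\|u_\kappa(1)\|_{L^2}$ is continuous in $b$. We will find anomalous
dissipation along $\kappa=1/n$ for one datum out of a fixed countable family,
and this is a Borel condition. Finally, by Ascoli's theorem, the pairs $(b,x)$
for which \eqref{ode} has a single solution form a $G_\delta$ set. The measure of
its sections is thus a Borel function of $b$.

\medskip
\noindent{\bf Proof of Theorem \ref{main}.} For (i), note that
$C^\alpha\subset H^s$ if $s<\alpha$. Apply Theorem \ref{above} with $m$ the
uniform measure on the constant fields $|c|\le1$.

For (ii), take $\alpha<\alpha'<\beta<1/2$. The field $w$ is uniformly
$C^\beta$ in $x$, and for every $p<\infty$
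\[
\big(\E\sup_x|w(t,x)-w(t',x)|^p\big)^{1/p}
\le C_p\sum_m\lambda_m^{-\beta}\min\big(1,\sqrt{\lambda_m|t-t'|}\big)
\le C_p'\,|t-t'|^\beta.
\]
By Kolmogorov's criterion $w\in V^{\alpha'}$ almost surely. Let $m$ be the law
of $w$ conditioned on a large closed ball of $V^{\alpha'}$, which is compact in
$V^\alpha$. Then apply Theorem \ref{below}.\cqfd

\noindent{\bf Remarks.}\\
1. For $\alpha>1/2$ the well posed fields form a dense $G_\delta$ subset of
$V^\alpha$. They are therefore also generic in the sense of Baire for the
H\"older norm, although smooth fields are not dense.\\
2. By Fubini's theorem, a random divergence free field in $L^2H^s$, $s>1/2$, is
almost surely well posed as soon as its space-time average has a density
conditionally on the rest of the field.

\section{Preliminary results}\label{prelim}
For a continuous function $h$ on $I=[a,a+|I|]$, let $h(J)$ be its increment over
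$J\subset I$, and put
\[
[h]_{I,\sigma}=\Big(\sum_{J\subset I,\ |J|=\sigma}|h(J)|^2\Big)^{1/2}.
\]
The left and right halves of $J$ are $J^-$ and $J^+$.

\begin{lemma}\label{young}
One has $\sup_I|h-h(a)|\le\sum_{\sigma\le|I|}[h]_{I,\sigma}$, and for
$\varphi\in L^1(I)$
\[
\Big|\int_Ih\,\varphi\Big|\le|h(a)|\,\Big|\int_I\varphi\Big|
+\sum_{J\subset I}|h(J^-)|\,\Big|\int_{J^+}\varphi\Big|.
\]
\end{lemma}
\noindent{\bf Proof.} For dyadic $t$, the interval $[a,t]$ is a union of dyadic
intervals of distinct lengths, which gives the first bound. For the second,
$\int_Ih\varphi$ is the limit of $\sum_{|J|=\sigma}h(\min J)\int_J\varphi$ as
$\sigma\to0$. Cutting one $J$ in two changes this sum by
$h(J^-)\int_{J^+}\varphi$.\cqfd

Let $\omega_\nu(y)=\nu^d(1+\nu|y|)^{-d-1}$. For $g$ of frequency $\nu$ and a
continuous curve $\gamma$, define
\[
S_J(g,\gamma)=\int_{\R^d}\omega_\nu(y)\,\Big|\int_Jg(t,\gamma(t)+y)\,dt\Big|\,dy,
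\qquad
S_{I,\sigma}=\Big(\sum_{J\subset I,\ |J|=\sigma}S_J^2\Big)^{1/2}.
\]

\begin{lemma}\label{perturb}
One has $|\int_Ig(t,\gamma)\,dt|\le C\,S_I(g,\gamma)$. If $h$ is continuous with
$|h|\le1/\nu$ on $I$, then
\[
\Big|\int_I\big(g(t,\gamma+h)-g(t,\gamma)\big)\,dt\Big|\le
C\nu\Big(\sup_I|h|\;S_I(g,\gamma)
+\sum_{\sigma<|I|}[h]_{I,\sigma}\,S_{I,\sigma}(g,\gamma)\Big),
\]
where $C$ depends only on $d$.
\end{lemma}
\noindent{\bf Proof.} Take a Schwartz function $k$ with $\hat k=1$ on the unit
ball, and let $k_\nu=\nu^dk(\nu\,\cdot)$. Then
$g(t,x+z)=\int g(t,x+y)\,k_\nu(y-z)\,dy$. The case $z=0$ gives the first bound.
The function $h_y(t)=k_\nu(y-h(t))-k_\nu(y)$ satisfies
\[
|h_y(t)|\le C\nu\,\omega_\nu(y)\,|h(t)|,\qquad
|h_y(J)|\le C\nu\,\omega_\nu(y)\,|h(J)|.
\]
Apply Lemma \ref{young} to $h_y$ and $\varphi(t)=g(t,\gamma(t)+y)$ and integrate
in $y$. Then use the Cauchy-Schwarz inequality on the intervals of each
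length.\cqfd

\section{The case above $1/2$}\label{secabove}
\subsection{Presentation}
We regard $c$ as a second variable, constant along trajectories. Fix $R$ and a
Borel field $b\in L^2H^s$, and put
\[
M=\|b\|_{L^2H^s},\qquad \ep=\tfrac14\min\big(s-\tfrac12,\,1\big).
\]
In this section $C$ depends only on $d$, $s$ and $R$.

\begin{defi}
A {\em trajectory} is a pair $(c,\gamma)$ with $c\in B_R$ and
$\gamma:[0,1]\to\T^d$ an absolutely continuous solution to
$\dot\gamma=c+b(t,\gamma)$. A measure $\pi$ on trajectories is {\em admissible}
if for each $t$ its image by $(c,\gamma)\mapsto(c,\gamma(t))$ is at most
Lebesgue measure.
\end{defi}

\begin{theorem}\label{lusin}
Let $\pi$ be admissible. There are sets $G^\eta$, $\eta>0$, increasing as $\eta$
decreases, whose complements have $\pi$-measure at most $\eta$ and such that
\[
|\gamma(t)-\gamma'(t)|\le L\,\big(|\gamma(t')-\gamma'(t')|+|c-c'|\big),\qquad
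L=\exp\big(C(1+M^2/\eta)^{1/\ep}\big),
\]
for all $(c,\gamma),(c',\gamma')\in G^\eta$ and all $t,t'\in[0,1]$.
\end{theorem}

\noindent{\bf Remark.} Nothing is assumed here on $\dv b$. As in \cite{CD,Ja},
only the compression of the trajectories matters.

\medskip

The proof has two parts which feed each other. If the oscillations of $b$ cancel
along two trajectories, their relative motion is almost uniform on short
intervals (Step 2). If all relative motions in a family are almost uniform, the
family satisfies \eqref{free} up to a small loss (Step 3). So the oscillations
cancel along most of its members. The argument is not circular, because it can
be organized as an induction on the product of the frequency and the length of
the time interval.

\subsection{Proof of Theorem \ref{lusin}}
\step{Step 1: Good trajectories.}
Write $b=\sum_\nu b_\nu$ with $b_\nu$ of frequency $\nu$, so that
$\|b_\nu\|_{[0,1]}\le CM\nu^{-s}$. Under $\pi$, the point $\gamma(t)$ has a
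density at most $C$. After discarding a null set, we may thus assume that
$b(t,\gamma(t))=\sum_\nu b_\nu(t,\gamma(t))$ in $L^1(0,1)$ for every trajectory.
Define
\[
q_{\nu,\tau}(\gamma)=\nu\,S_{[0,1],\tau}(b_\nu,\gamma).
\]
The quantity $S_J$ is subadditive in $J$. Hence, for $n$ a power of $2$,
\begin{equation}
q_{\nu,\tau}\le n^{1/2}\,q_{\nu,\tau/n}.\label{subdivide}
\end{equation}
Fix a length $\tau_*\le\tau_0$, where $\tau_0=\tau_0(d,s)$ is chosen in Step 2.
For $N\in\{1,2,4,\dots,\infty\}$, let $G_N$ be the set of trajectories such that
\begin{equation}
q_{\nu,\tau}\le(\tau/\nu)^\ep\qquad\mbox{whenever}\quad\tau\le\tau_*
\ \mbox{ and }\ \nu\tau\le N.\label{good}
\end{equation}

\step{Step 2: Relative motion of two good trajectories.}
Let $I=[a,a+\tau]$ and $\mu$ satisfy
\begin{equation}
\tau\le\tau_*,\qquad\mu\tau\le N.\label{range}
\end{equation}
Take $(c,\gamma),(c',\gamma')\in G_N$ and let $h$ be any continuous lift to
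$\R^d$ of $\gamma'-\gamma$. Put
\[
e(t)=h(t)-h(a)-(t-a)(c'-c),\qquad r_0=\mu^{-1}+|h(a)|+\tau|c'-c|.
\]
We claim that
\begin{equation}
[e]_{I,\sigma}\le C\sigma^\ep r_0\quad(\sigma\le\tau),\qquad
\sup_I|e|\le C\tau^\ep r_0\le r_0/4.\label{relative}
\end{equation}
The number $\rho=r_0+\sup_I|h|+\sup_\sigma[h]_{I,\sigma}$ is finite, since $h$
has bounded variation, and $1/\rho\le\mu$. One has $e=\sum_\nu e_\nu$ with
\[
e_\nu(t)=\int_a^t\big(b_\nu(t',\gamma+h)-b_\nu(t',\gamma)\big)\,dt'.
\]
If $\nu\le1/\rho$, apply Lemma \ref{perturb} on each $J\subset I$ of length
$\sigma$ and take the $\ell^2$ norm in $J$. As $\nu\sigma\le N$, \eqref{good}
yields
\[
[e_\nu]_{I,\sigma}\le C\rho\sum_{\sigma'\le\sigma}q_{\nu,\sigma'}(\gamma)
\le C\rho\,(\sigma/\nu)^\ep.
\]
If $\nu>1/\rho$, estimate the two curves separately:
\[
[e_\nu]_{I,\sigma}\le C\nu^{-1}\big(q_{\nu,\sigma}(\gamma)
+q_{\nu,\sigma}(\gamma')\big).
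\]
For $\nu\le\mu$ this is again at most $C\rho(\sigma/\nu)^\ep$. For $\nu=n\mu$
with $n\ge2$, the pair $(\nu,\sigma/n)$ is covered by \eqref{good} because
$\nu\sigma/n=\mu\sigma\le N$. By \eqref{subdivide},
\[
\nu^{-1}q_{\nu,\sigma}\le\mu^{-1}n^{-1/2}q_{\nu,\sigma/n}
\le\rho\,(\sigma/\nu)^\ep.
\]
Summing in $\nu$ gives $[e]_{I,\sigma}\le C\rho\,\sigma^\ep$, and Lemma
\ref{young} gives $\sup_I|e|\le C\rho\,\tau^\ep$. Therefore
$\rho\le Cr_0+C\tau^\ep\rho$. For $\tau_0$ small enough we get $\rho\le Cr_0$ and
\eqref{relative}.

\step{Step 3: Averaging along good trajectories.}
Let $\mu\ge2$ and let $I$ satisfy \eqref{range}. We claim that for every $g$ of
frequency $\mu$
\begin{equation}
\int_{G_N}\Big|\int_Ig(t,\gamma(t))\,dt\Big|^2d\pi\le
C\mu^{\ep-1}\|g\|_I^2.\label{average}
\end{equation}
Let $K\ge2$ be the smallest power of $2$ with $K\ge\mu^{\ep^2/2}$, and let
$r=K/\mu$. Until the last paragraph of this step we only consider intervals
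$I=[a,a+\tau]$ which satisfy \eqref{range} and
\begin{equation}
C_1K\tau^\ep\le1,\label{short}
\end{equation}
with $C_1=C_1(d,s)$ large. For such an interval put
\[
Q_I=\{(y,v)\in\R^{2d}:\ |y|+\tau|v|\le r\},\qquad
\gamma^{y,v}(t)=\gamma(t)+y+(t-a)v.
\]
An {\em $I$-bundle} is a measure $m$ on the quadruples $(c,\gamma,y,v)$ with
$(c,\gamma)\in G_N$, $(y,v)\in Q_I$ and $|v|\le1$, whose image by
$(c+v,\gamma^{y,v}(t))$ is at most Lebesgue measure for each $t\in I$. The
restriction of $\pi$ to $G_N$, with $y=v=0$, is one. Let $\Lambda(\tau)$ be the
best constant in
\[
\int\Big|\int_Ig(t,\gamma^{y,v}(t))\,dt\Big|^2dm\le\Lambda(\tau)\,\|g\|_I^2,
\]
over all $I$ of length at most $\tau$, all $I$-bundles and all $g$ of frequency
$\mu$. Under $m$, the point $\gamma^{y,v}(t)$ has a density at most $C$. Hence
$\Lambda(\tau)\le C\tau$. We are going to prove that
\begin{equation}
\Lambda(\tau)\le C\max\big(r,\,\Lambda(\tau/K)\big).\label{induction}
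\end{equation}
By the bound just given and the monotonicity of $\Lambda$, it suffices to treat
a bundle $m$ on an interval of length exactly $\tau\ge r$.

\smallskip
\noindent{\em (a) Reduction to finitely many curves.} Let $\mathcal F$ be a
maximal subset of $G_N$ whose distinct elements satisfy
$|\gamma(a)-\gamma'(a)|+\tau|c-c'|\ge r$. It is finite. Assign to each
$(c,\gamma)\in G_N$ the first $(\bar c,\bar\gamma)\in\mathcal F$ for which this
quantity is less than $r$. Step 2 applies to these two trajectories with
$r_0\le2r$. Thanks to \eqref{short}, for $(y,v)\in Q_I$,
\[
\gamma^{y,v}=\bar\gamma^{\bar y,\bar v}+e,\qquad \mu\sup_I|e|\le1,\qquad
\mu\,[e]_{I,\sigma}\le(\sigma/\tau)^\ep.
\]
Here $\bar v=v+c-\bar c$ and $\bar y=y+h(a)$, where $h(a)$ is a shortest lift of
$\gamma(a)-\bar\gamma(a)$. In particular $(\bar y,\bar v)\in2Q_I$. By Lemma
\ref{perturb},
\[
\Big|\int_Ig(t,\gamma^{y,v})\,dt\Big|\le C\sum_{\sigma\le\tau}(\sigma/\tau)^\ep\,
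S_{I,\sigma}(g,\bar\gamma^{\bar y,\bar v}).
\]
Consider the part of $m$ assigned to one element of $\mathcal F$. By the bundle
condition at time $a$, its image by $(\bar y,\bar v)$ is at most Lebesgue
measure. It is therefore enough to prove, for every $g$ of frequency $\mu$,
\begin{equation}
\sum_{\mathcal F}\int_{2Q_I}\Big|\int_Ig(t,\bar\gamma^{y,v})\,dt\Big|^2dy\,dv
\le C\Lambda(\tau/K)\,\|g\|_I^2.\label{model}
\end{equation}
Indeed, apply \eqref{model} to the translates in $x$ of ${\bf 1}_J\,g$. By
Minkowski's inequality, the square of the $L^2$ norm of $S_J$ on
$\mathcal F\times2Q_I$ is at most $C\Lambda(\tau/K)\|g\|_J^2$. That of
$S_{I,\sigma}$ is then at most $C\Lambda(\tau/K)\|g\|_I^2$, and the sum in
$\sigma$ converges.

\smallskip
\noindent{\em (b) Orthogonality.} Choose a Schwartz function $W_0\ge0$ on
$\R^{2d}$, with $W_0\ge1$ on $\{|y|+|v|\le2\}$ and with $\widehat{W_0}$ supported
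in the ball of radius $1/8$. Put $W(y,v)=W_0(y/r,\tau v/r)$. Cut $I$ into $K$
consecutive intervals $J_l$ of length $\tau/K$, and set
\[
g_l(y,v)=\int_{J_l}g\big(t,\bar\gamma(t)+y+(t-a)v\big)\,dt.
\]
This is a superposition of plane waves in $(y,v)$, with frequencies
$(\xi,(t-a)\xi)$ where $t\in J_l$ and $|\xi|>\mu/2$. Two such waves are
orthogonal in $L^2(W\,dy\,dv)$ unless
\[
|\xi-\xi'|\le\frac1{8r},\qquad|(t-a)\xi-(t'-a)\xi'|\le\frac\tau{8r}.
\]
These conditions force $|t-t'|\,|\xi|\le\tau/(4r)$, so $|t-t'|\le\tau/(2K)$.
Only adjacent intervals interact, and
\begin{equation}
\int_{2Q_I}\Big|\sum_lg_l\Big|^2\le\int W\Big|\sum_lg_l\Big|^2
\le3\sum_l\int W|g_l|^2.\label{ortho}
\end{equation}

\smallskip
\noindent{\em (c) The new bundles.} We show that
\begin{equation}
\sum_{\mathcal F}\int_{Q_I}|g_l|^2\,dy\,dv\le C\Lambda(\tau/K)\,\|g\|_{J_l}^2.
\label{newbundle}
\end{equation}
Take the counting measure on $\mathcal F$ times Lebesgue measure on $Q_I$, and
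move the origin of time to $a_l=\min J_l$. This replaces $y$ by $y+(a_l-a)v$ and
maps $Q_I$ into $Q_{J_l}$. Also $|v|\le r/\tau\le1$.

Since $r\le1$, each element of $\mathcal F$ contributes a density at most $1$ to
the image of this measure by $(\bar c+v,\bar\gamma^{y,v}(t))$. If two elements
contribute at the same point, then $\tau|\bar c-\bar c'|\le2r$, and some lift $h$
of $\bar\gamma'-\bar\gamma$ has $|h(t)|\le2r$. By \eqref{relative},
$|h(a)|\le4r+(3r+|h(a)|)/4$, so $|h(a)|\le7r$. As $\mathcal F$ is $r$-separated,
at most $C$ elements contribute at any point. Our measure is therefore $C$ times
a $J_l$-bundle, and \eqref{newbundle} follows.

The same bound holds with $Q_I$ replaced by any translate $(y_0,v_0)+Q_I$. Indeed
this amounts to replacing $g$ by $g(t,x+y_0+(t-a)v_0)$, which has the same
frequency and the same norm. Now $W$ is bounded by a combination of indicator
functions of such translates, with nonnegative coefficients of sum at most $C$.
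So \eqref{ortho} and \eqref{newbundle} give \eqref{model}, and \eqref{induction}
is proved.

\smallskip
We iterate \eqref{induction} $n=\lceil2/\ep^2\rceil$ times. As $K^{-n}\le1/\mu$,
this gives $\Lambda(\tau)\le CK/\mu$. Finally, an interval satisfying only
\eqref{range} can be cut into at most $CK^{1/\ep}$ intervals satisfying
\eqref{short}. By the Cauchy-Schwarz inequality, the left-hand side of
\eqref{average} is at most $CK^{1+1/\ep}\mu^{-1}\|g\|_I^2$. Since
$K^{1+1/\ep}\le C\mu^\ep$, the claim follows.

\step{Step 4: Most trajectories are good.}
Let $\tau\le\tau_*$. If $\nu\tau\le1$, the inequalities of Minkowski and
Cauchy-Schwarz give
\[
\int q_{\nu,\tau}^2\,d\pi\le C\nu^2\tau\,\|b_\nu\|^2_{[0,1]}
\le CM^2\nu^{1-2s}\,(\nu\tau).
\]
If $\nu\tau\ge2$, apply \eqref{average} with $N=\nu\tau/2$ to the translates of
$b_\nu$, on both halves of each interval of length $\tau$. This gives
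\[
\int_{G_{\nu\tau/2}}q_{\nu,\tau}^2\,d\pi\le C\nu^{1+\ep}\|b_\nu\|^2_{[0,1]}
\le CM^2\nu^{1+\ep-2s}.
\]
As $2s-1\ge8\ep$ and $3\ep\le1$, both bounds are at most
$CM^2\nu^{-7\ep}(\nu\tau)^{3\ep}$.

A trajectory outside $G_\infty$ violates the inequality in \eqref{good} for some
pair $(\nu,\tau)$ with $\tau\le\tau_*$. Either this happens for a pair with
$\nu\tau\le1$, or it happens for a pair with $\nu\tau\ge2$ minimal. In the second
case the trajectory belongs to $G_{\nu\tau/2}$. By Chebyshev's inequality,
\[
\pi(G_\infty^c)\le CM^2\sum_\nu\sum_{\tau\le\tau_*}(\nu/\tau)^{2\ep}\,
\nu^{-7\ep}(\nu\tau)^{3\ep}\le CM^2\tau_*^\ep.
\]
Let $\tau_*\le\tau_0$ be the largest length for which this bound is at most
$\eta$, and put $G^\eta=G_\infty$. These sets increase as $\eta$ decreases.

For two trajectories in $G_\infty$ we may let $\mu\to\infty$ in \eqref{relative}.
On a dyadic interval $[a,a+\tau_*]$, the function $D(t)=|h(t)|+\tau_*|c-c'|$ then
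satisfies
\[
|D(t)-D(a)|\le\tau_*|c-c'|+D(a)/4.
\]
Hence $\frac38D(a)\le D(t)\le\frac94D(a)$ there, and $D(t)\le6^{1/\tau_*}D(t')$
for all $t,t'\in[0,1]$. Choosing the lift $h$ which is shortest at time $t'$
concludes the proof.\cqfd

\subsection{Proof of Theorem \ref{above}}
By Theorem \ref{lusin}, an admissible measure is carried by a set on which a
trajectory is a measurable function of $(c,\gamma(0))$.

Suppose that forward uniqueness fails for a set of $c$ of positive measure. Then
there are $R$, a test function $\psi$ and a compact set $Z\subset B_R$ of
positive measure such that, for each $c\in Z$, the field $b+c$ has a solution
satisfying \eqref{nontrivial}. The set of these pairs $(c,u)$ is compact and
metrizable when $L^\infty$ is given its weak-$*$ topology. It thus admits a Borel
selection $c\mapsto u_c$. Put $u_c=0$ for $c\notin Z$.

The functions $1$ and $1+u_c(t,x)$ are nonnegative solutions to the continuity
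equation on $B_R\times\T^d$ for the field $(0,c+b)$, with the same initial datum.
Let $\pi_1,\pi_2$ be given by the superposition principle. The measure
$(\pi_1+\pi_2)/3$ is admissible. So $\pi_1$ and $\pi_2$ are images of the same
initial measure by the same map. Thus $u_c=0$ for a.e.\ $c$, a contradiction.

The same argument for $-b(1-t,x)$ gives backward uniqueness, so $b+c$ is well
posed for a.e.\ $c$. For any $R$, the measure $\pi_1$ defines for a.e.\
$c\in B_R$ a measure preserving flow of $b+c$, which must be $X_c$. The Lipschitz
estimate is Theorem \ref{lusin} for $\pi_1$.\cqfd

\section{The case below $1/2$}\label{secbelow}
\subsection{The result}
In this section all tori carry their normalized measure, $\|\cdot\|$ is the $L^2$
norm, and $C$ depends only on $d,\beta,\delta$ and $\|b\|_\infty$. For $\kappa>0$
let $U_t$ be the solution operator of \eqref{pde} for the field $b+w$. Then
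$U_t\otimes U_t$ propagates the density of two particles which follow
\begin{equation}
dX=(b+w)(t,X)\,dt+\sqrt{2\kappa}\,dW\label{sde}
\end{equation}
with the same field and independent Brownian motions.

\begin{theorem}\label{pair}
Let $p_0\ge0$ be smooth on $\T^{2d}$, with $\int p_0(x,x')\,dx=1$ for all $x'$.
Then for all $\kappa>0$ and $t>0$
\begin{equation}
\big\|\E\,(U_t\otimes U_t)\,p_0-1\big\|^2\le
C\,t^{-d/(1-2\beta)}\,e^{-t/C}.\label{pairbound}
\end{equation}
\end{theorem}

\noindent{\bf Remarks.}\\
1. The bound depends neither on $\kappa$ nor on $p_0$, which may be concentrated
arbitrarily close to the diagonal.\\
2. For $t\le1$, the two particles are within distance $r$ with probability at
most $C(r\,t^{-1/(1-2\beta)})^{d/2}$. The length $t^{1/(1-2\beta)}$ is the one
suggested in section \ref{elementary}.

\subsection{Proof of Theorem \ref{pair}}
\step{Step 1: A closed equation.}
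Fix $\kappa$. By the energy estimate, $U_t$ converges strongly when the
divergence free field converges boundedly and a.e. We may therefore assume that
$b$ is smooth, and that the sum in \eqref{defw} stops at an arbitrarily large
level $n$ with $\kappa\lambda_n>1$.

Write $z=(x,x')$ and let $\phi$ be the vector of all phases. Let $B(t,z,\phi)$ be
the pair of values of $b+w$ at $x$ and $x'$. Then $\dv_zB=0$ and $|B|\le C$. The
two particles and the phases form a diffusion on a torus. Its density $1+f$ is
smooth, and
\begin{equation}
\partial_tf+\dv_z(Bf)=\kappa\Delta_zf+\mathcal Lf,\qquad
\mathcal L=\sum_{m,j}\lambda_m\partial_{\phi_{m,j}}^2,\qquad f(0)=p_0-1.\label{FP}
\end{equation}
The left-hand side of \eqref{pairbound} is at most $\mathcal E(t)=\|f(t)\|^2$,
and
\[
\mathcal E'=-2\mathcal D,\qquad\mathcal D=\kappa\|\nabla_zf\|^2
+\sum_{m,j}\lambda_m\|\partial_{\phi_{m,j}}f\|^2.
\]
For $m\ge0$, let $P_m$ be the projection on the frequencies $\xi\in\Z^{2d}$ in
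$z$ with $\lambda_m/4<|\xi|_\infty\le\lambda_m$. Put $y_m=\|P_mf\|^2$.

The function $\int f\,dx$ solves the one-particle version of \eqref{FP} with zero
datum, so it vanishes. This has two consequences. First,
$\mathcal E=\sum_{m\ge0}y_m$. Second, $1+f$ is a probability density in $x$ for
each $(x',\phi)$, so its Fourier coefficients in $x$ are bounded by $1$. Hence
\begin{equation}
\sum_{l<m}y_l\le(3\lambda_m)^d.\label{low}
\end{equation}

\step{Step 2: The dissipation in $\phi$ controls the oscillations in $z$.}
We claim that for each $m\ge0$ there is a function $H_m(t)$ with
$|H_m|\le C\lambda_m^{\beta-1}\mathcal E$ such that
\begin{equation}
2y_m-y_{m+1}\le H_m'+C\lambda_m^{\beta-1/2}\sqrt{\mathcal D\mathcal E}
+C\lambda_m^{\beta-1}\mathcal D.\label{shell}
\end{equation}
Write $\lambda=\lambda_m$. If $\kappa\lambda>1$ then $y_m\le16\mathcal D/\lambda$,
and we take $H_m=0$. Assume now that $\kappa\lambda\le1$, so that $m\le n$.

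Let $\mathsf M$ be the average over all phases of level at least $m$, and let
$F=\mathsf Mf$. By Poincar\'e's inequality,
\begin{equation}
\|f-F\|^2\le\mathcal D/\lambda.\label{poincare}
\end{equation}
The part of level $m$ of $B$ is
$\delta\lambda^{-\beta}\sum_{i=1}^{2d}\cos\vartheta_i\;e_i$, where for
$1\le j\le d$
\[
\vartheta_j=3\lambda x_{j+1}+\phi_{m,j},\qquad
\vartheta_{d+j}=3\lambda x'_{j+1}+\phi_{m,j}.
\]
Let $i^*=i\pm d$ be the index of the same coordinate for the other particle.
Since $d\ge2$, $\vartheta_i$ depends neither on $z_i$ nor on $z_{i^*}$.

Split $P_m=\sum_{i=1}^{2d}\Pi_i$, where $\Pi_i$ keeps the frequencies for which
$i$ is the first index with $|\xi_i|=|\xi|_\infty$. Define the operator
\[
A=\sum_{i=1}^{2d}\cos\vartheta_i\;\partial_{z_i}^{-1}\,\Pi_i\,\mathsf M.
\]
Its norm is at most $C/\lambda$. It only involves frequencies
$|\xi|_\infty\le4\lambda$, so each derivative in $z$ placed before or after it
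costs a factor $C\lambda$. Moreover $\mathsf MA=0$, so that
$\langle f,A\,\cdot\rangle=\langle f-F,A\,\cdot\rangle$. We differentiate
$\langle f,Af\rangle$ using \eqref{FP}.

The transport term contributes
\[
\langle F,B\cdot\nabla_zAf\rangle+\langle f-F,B\cdot\nabla_zAf\rangle
-\langle f-F,A\dv_z(Bf)\rangle.
\]
The last two products are bounded by $C\|f-F\|\,\|f\|$. The viscous term
contributes $\kappa\langle f-F,(\Delta_zA+A\Delta_z)f\rangle$, which obeys the
same bound because $\kappa\lambda\le1$.

For the term $\mathcal Lf$, let $\mathcal L_\ge$ be the part of $\mathcal L$ of
level at least $m$. Then $\mathcal L_\ge A=-\lambda A$ and $A\mathcal L_\ge=0$,
while $A$ commutes with the derivatives in the other phases. The contribution is
thus
\[
-\lambda\langle f-F,Af\rangle-2\sum_{l<m}\sum_j\lambda_l
\langle\partial_{\phi_{l,j}}f,A\,\partial_{\phi_{l,j}}f\rangle,
\]
which is bounded by $C\|f-F\|\,\|f\|+C\mathcal D/\lambda$. With \eqref{poincare}
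we obtain
\begin{equation}
\langle F,B\cdot\nabla_zAf\rangle\le\frac d{dt}\langle f,Af\rangle
+C\lambda^{-1/2}\sqrt{\mathcal D\mathcal E}+C\lambda^{-1}\mathcal D.\label{cross}
\end{equation}

The left-hand side equals $\langle F,\mathsf M(B\cdot\nabla_zAf)\rangle$. The
$i$-th term of $Af$ contains a single phase of level $m$, and has zero average in
it. After averaging, only the two terms of $B$ which contain the same phase
remain, namely those in $\cos\vartheta_i$ and $\cos\vartheta_{i^*}$. In particular
$b$ disappears. Thus
\[
\mathsf M(B\cdot\nabla_zAf)=\frac\delta2\,\lambda^{-\beta}\,(P_mF+\mathcal R),
\qquad\mathcal R=\sum_i\cos(\vartheta_i-\vartheta_{i^*})\;
\partial_{z_{i^*}}\partial_{z_i}^{-1}\Pi_iF.
\]
For $i\in\{j,d+j\}$, the cosine in $\mathcal R$ shifts frequencies by
$\pm3\lambda(e_{j+1},-e_{j+1})$. The $2d$ cubes of radius $\lambda$ centered at
these points are disjoint, and they lie in $\lambda<|\xi|_\infty\le4\lambda$. The
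two indices which share the same shifts have disjoint spectra. Finally
$|\xi_{i^*}|\le|\xi_i|$ on the spectrum of $\Pi_i$. Hence
\[
\mathcal R=P_{m+1}\mathcal R,\qquad\|\mathcal R\|^2\le\tfrac12\|P_mF\|^2,
\]
and
\[
\langle F,P_mF+\mathcal R\rangle\ge\|P_mF\|^2-\sqrt{y_{m+1}/2}\;\|P_mF\|
\ge\tfrac12\|P_mF\|^2-\tfrac14y_{m+1}.
\]
By \eqref{poincare}, $\|P_mF\|^2\ge y_m-\mathcal D/\lambda$. Inserting this in
\eqref{cross} proves \eqref{shell}, with
$H_m=8\delta^{-1}\lambda^\beta\langle f,Af\rangle$.

\step{Step 3: Iteration.}
Sum \eqref{shell} over all levels from $m$ on. The left-hand side is at least
$\sum_{l\ge m}y_l$. Integrate over $[t,t+\ell]$, and recall that $\mathcal E$
decreases and that $2\int_t^{t+\ell}\mathcal D\le\mathcal E(t)$. With \eqref{low},
\[
\mathcal E(t+\ell)\le(3\lambda_m)^d+C\big(\lambda_m^{\beta-1}\ell^{-1}
+\lambda_m^{\beta-1/2}\ell^{-1/2}\big)\,\mathcal E(t).
\]
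The first term on the right is absent if $m=0$. Take
$\ell=\ell_m=C_2\lambda_m^{2\beta-1}$, with $C_2$ so large that the factor of
$\mathcal E(t)$ is at most $4^{-d}/2$. Then
\[
\mathcal E(t)\le2(3\lambda_{m+1})^d\quad\Longrightarrow\quad
\mathcal E(t+\ell_m)\le2(3\lambda_m)^d.
\]
The inequality on the left holds at $t=0$ for all large $m$. By downward
induction, $\mathcal E(t_m)\le2(3\lambda_m)^d$ for every $m\ge0$, where
\[
t_m=\sum_{l\ge m}\ell_l=t_0\,\lambda_m^{2\beta-1}.
\]
Here $t_0$ is finite because $\beta<1/2$. This gives
$\mathcal E(t)\le Ct^{-d/(1-2\beta)}$ for $t\le t_0$. For later times, the case
$m=0$ gives $\mathcal E(t+\ell_0)\le\mathcal E(t)/2$.\cqfd

\subsection{Proof of Theorem \ref{below}}
Take $p_0=k(x-x')$, where $k$ is a Fej\'er kernel. For a real function $\theta$
with zero mean,
\[
\big\langle\E(U_t\otimes U_t)p_0-1,\;\theta\otimes\theta\big\rangle
=\E\,\langle k*U_t^*\theta,\,U_t^*\theta\rangle.
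\]
This tends to $\E\|U_t^*\theta\|^2$ as $k$ tends to the Dirac mass. Let
$(\theta_i)$ be an orthonormal family of such functions. The
$\theta_i\otimes\theta_i$ are then orthonormal, and Bessel's inequality gives
\begin{equation}
\sum_i\big(\E\|U_t^*\theta_i\|^2\big)^2\le C\,t^{-d/(1-2\beta)}e^{-t/C}.\label{HS}
\end{equation}
Now $U_t^*$ is the solution operator for the field $-(b+w)(t-\cdot)$, and
$-w(t-\cdot)$ has the same law on $[0,t]$ as $w$. Since $b$ is arbitrary,
\eqref{HS} also holds for $U_t$. With a single function, and $\|U_t\|\le1$ for
$t\le1$, this proves (a).

For (b) and (c) it suffices to treat a fixed rational $T>0$, since each property
passes to longer intervals. Let $(\theta_i)$ be the real trigonometric basis of
the functions with zero mean, and let $\kappa\to0$ along the sequence $1/n$. By
\eqref{HS} and Fatou's lemma, $\E\liminf_\kappa\|U_T\theta_i\|^2\to0$ as
$i\to\infty$, and likewise for $U_T^*$. So almost surely
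\[
\inf_i\,\liminf_\kappa\|U_T\theta_i\|=0,\qquad
\inf_i\,\liminf_\kappa\|U_T^*\theta_i\|=0.
\]
The first identity gives anomalous dissipation. By the second, for some $i$ the
backward viscous solutions equal to $\theta_i$ at time $T$ have a weak limit
point $u$ with $\|u(0)\|<1=\|u(T)\|$. This $u$ is a bounded solution with
$\kappa=0$. The forward viscous solutions issued from $u(0)$ have a limit point
$\tilde u$ with $\|\tilde u(T)\|\le\|u(0)\|$. Then $u-\tilde u$ is the solution
required in (b).

For (c), start two solutions $X,X'$ of \eqref{sde} from the same uniformly
distributed point $x$. For fixed $\kappa$ the transition probabilities are weakly
continuous in the starting point. So the law of $(X_T,X_T')$, averaged over $w$,
is the weak limit of $\E(U_T\otimes U_T)p_0$ as $k$ tends to the Dirac mass. By
\eqref{pairbound},
\[
{\mathbb P}\big(|X_T-X_T'|<r\big)\le C_T\,r^{d/2}\qquad\mbox{for all }\kappa,r>0.
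\]
Fix $w$ and $x$. Since $b+w$ is continuous, the laws of $X$ are tight as
$\kappa\to0$, and their limit points are carried by solutions to \eqref{ode}. If
that solution is unique on $[0,T]$, then $|X_T-X'_T|\to0$ in probability. By
Fatou's lemma, the set of such $(w,x)$ has measure at most $C_Tr^{d/2}$ for every
$r$. It is thus negligible.\cqfd

\subsection{An autonomous example}
Theorem \ref{above} contains the autonomous case, and for $d\ge3$ its exponent is
sharp there too. Write $x=(x_1,x')$. Take $w$ as in \eqref{defw} on $\T^{d-1}$,
with stationary phases defined for all real times. Let
$\chi\in C_c^\infty(-\pi,\pi)$ equal $1$ on $[-1,1]$, and extend
\[
b(x)=\big(0,\ \chi(x_1)\,w(x_1,x')\big)
\]
periodically in $x_1$. This field is divergence free, and it is of class
$C^\alpha$ for all $\alpha<\beta$.

Fix $c$ with $c_1>0$, and $0<T<\min(1,c_1)$. Regard $x_1$ as time, and apply
Theorem \ref{below}(b) to the field $(c'+w)/c_1$. Almost surely we obtain a
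bounded solution $v$ of $\dv((b+c)v)=0$ on $\R\times\T^{d-1}$ which vanishes for
$x_1\le0$ but not on $0<x_1<T$. Beyond $x_1=T$ it is continued as any bounded
solution. The periodization in $x_1$ of ${\bf 1}_{(-1,0)}(x_1-c_1t)\,v(x)$ is then
a nonzero bounded solution for $b+c$ on $0\le t\le1$, with zero datum. The case
$c_1<0$ is symmetric. By Fubini's theorem, almost surely $b+c$ is ill posed for
a.e.\ $c\in\R^d$.

\section{The critical case}
Neither proof reaches $\alpha=1/2$. In section \ref{secabove}, the loss $\mu^\ep$
in \eqref{average} and the Young integrals both use the strict inequality
$s>1/2$. In section \ref{secbelow}, the times $\ell_m$ are no longer summable at
$\beta=1/2$.

Two other points are not settled here. Theorem \ref{above} gives uniqueness of
the flow, but it does not say that \eqref{ode} has a single solution for a.e.\
$x$. And among autonomous fields in dimension $d\ge3$, we have shown that the
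exponent of Theorem \ref{above} is sharp, but not that ill posedness is prevalent
below it.

\end{document}
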